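\documentclass[11pt]{article}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\AG}{\mathrm{AG}}
\renewcommand{\proof}{\noindent{\bf Proof.}\ }
\newcommand{\Qed}{\hfill $\Box$ \medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Point sets without long secants in planes of prime order}
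\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $(k,n)$-arc of $\PG(2,q)$ is a set of $k$ points with at most $n$ on a line. Barlotti observed in 1956 that $k\le (n-1)q+n$. We prove that in planes of prime order this bound is not asymptotically sharp for any $n\ge3$: there is a constant $c=c(n)>0$ such that $k\le(n-1-c)p$ for all large primes $p$. In particular, more than $(2-c)p$ points of $\PG(2,p)$ always include four collinear ones. As consequences, a $t$-semiarc of type $(0,1,n)$ has $t>cp/(n-1)$, and a near-MDS code of dimension $r\ge3$ over $\GF(p)$ has length less than $(2-c)p+r$.
\end{abstract}

\section{Introduction}

A {\it $(k,n)$-arc} of $\PG(2,q)$ is a set $\cK$ of $k$ points meeting every line in at most $n$ points. For $P\in\cK$, the sum of $n-|\ell\cap\cK|$ over the lines $\ell$ through $P$ equals
\[\delta=(n-1)q+n-k.\]
We call $\delta$ the {\it deficiency} of $\cK$. The inequality $\delta\ge0$ is Barlotti's bound \cite{Bar}. Conics have $n=2$ and $\delta=1$, and Denniston's arcs \cite{Den} have $\delta=0$ whenever $q$ is even and $n\mid q$. Other examples are the point sets of type $(0,1,n)$. These are {\it $t$-semiarcs}, that is, they have exactly $t$ tangents at each point, and $\delta=(n-1)t$.

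Csajb\'ok \cite{Cs} showed that a $t$-semiarc of $\PG(2,q)$ with a secant of the greatest possible length has $t\ge(q-1)/2$. It is natural to ask whether $t$ must also be linear in $q$ at the other extreme, when all secants have the same bounded length $n\ge3$. The semiarcs of type $(0,1,n)$ with $t=1$ were determined by G\'acs \cite{Gacs}. The question is a special case of an old problem: must the deficiency of a $(k,n)$-arc be linear in $q$?

For $n=3$ and $q>3$, Thas \cite{Thas} proved $k\le 2q+1$. Ball, Blokhuis and Mazzocca \cite{BBM} excluded $\delta=0$ for $q$ odd and $1<n<q$. For $q=p$ prime and $n\le(p+1)/2$, Ball \cite{Ball96} proved $k\le(n-1)p+1$. To our knowledge, for fixed $n$ all earlier bounds improve Barlotti's by a constant only. Whether $(k,3)$-arcs satisfy $k\le(2-c)q$ is a well-known question attributed to Blokhuis; see the survey \cite{BH} for the background.

The aim of this paper is to settle the problem in planes of prime order. In Theorem \ref{main} we prove that for every $n\ge3$ there is a $c=c(n)>0$ such that, for all large primes $p$, every $(k,n)$-arc of $\PG(2,p)$ has
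\[k\le(n-1-c)p.\]
The proof is by compactness and gives no value for $c$. We do not treat proper prime powers.

In Section \ref{sec:curve} we show that an arc of deficiency $o(p)$ cannot lie on a curve of bounded degree. The rest of the paper shows that it nearly does. Its intersection numbers with lines are the values of a polynomial $h$ of degree less than $p$. In Section \ref{sec:bundle} we obtain from $h$ a vector bundle of rank two or three with a connection. In Section \ref{sec:der} we use this to control the derivatives of $h$, and in Section \ref{sec:main} Stepanov's method \cite{Step} gives an algebraic equation for $h$ and then the curve. The use of Bogomolov's inequality to study point sets goes back to Reider \cite{Rei}.

Throughout, $p$ is an odd prime, $\F$ is the algebraic closure of $\GF(p)$, $n\ge3$, and
\[X=x^p-x,\qquad Y=y^p-y,\qquad \theta=X\partial_x+Y\partial_y.\]

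\section{Arcs on curves of small degree}
\label{sec:curve}

We use the same letter for a curve and its equation.

\begin{theorem}[\cite{SV}]
\label{SV}
Let $\Gamma$ be an irreducible plane curve over $\F$ of degree $e$, where $2\le e<p$.
\begin{enumerate}[(a)]
\item For a branch of $\Gamma$, let $j_1<j_2$ be its intersection numbers with a general line through its centre and with its tangent. The sum of $j_1+j_2-3$ over all branches is at most $3e(e-2)$. In particular, $\Gamma$ has finitely many flexes.
\item $\Gamma$ does not divide $\theta\Gamma$, and $\Gamma$ contains at most $e(p+e-1)/2$ points of $\AG(2,p)$.
\end{enumerate}
\end{theorem}

\begin{lemma}
\label{interp}
Let $I$ be an ideal of finite codimension $l>0$ in $\F[x,y]$, containing an irreducible polynomial $\Gamma$ of degree $e$. Then every polynomial is congruent modulo $I$ to one of degree at most $l/e+3e/2$.
\end{lemma}
\proof
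Modulo $\Gamma$, the polynomials of degree at most $j$ form a space of dimension at least $ej-e(e-3)/2$. Hence $I$ contains a polynomial $P$, not divisible by $\Gamma$, of degree $j\le l/e+(e-1)/2$. The complete intersection $\Gamma=P=0$ imposes independent conditions on curves of degree $e+j-2$, see \cite{EGH}.
\Qed

The next lemma is modelled on the interpolation identity for tangents of arcs in \cite{Ball12}.

\begin{lemma}
\label{rel}
Let $U$ be the affine part of a $(k,n)$-arc $\cK$ with $\delta\le p-3$. There are non-zero linear functionals $\lambda_u$ on $\F[x,y]$, $u\in U$, such that $\lambda_u(P)$ depends only on the terms of degree $\delta$ in the Taylor expansion of $P$ at $u$, and
\[\sum_{u\in U}\lambda_u(P)=0,\qquad \sum_{u\in U}\lambda_u\big((\ell-\ell(u))P\big)=0\]
for every linear form $\ell$ and every $P$ of degree at most $p-3$.
\end{lemma}
\proof
For $u=(a,b)$ put $L_u=a\xi+b\eta$. Choose a non-zero vector $w$ in each of the $p+1$ directions. Let $\Lambda$ be the product of the forms $L_w$, with exponent $n-2$ if the direction belongs to $\cK$ and $n-1$ otherwise. Since $\cK$ is a $(k,n)$-arc,
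\[f_u=\Lambda\Big/\prod_{v\in U\setminus\{u\}}(L_u-L_v)\]
is a form in $\xi,\eta$, and its degree is $\delta$. Lagrange interpolation gives $\sum_u f_uL_u^j=0$ for $0\le j\le|U|-2$. As $|U|\ge2p-\delta$, for $0\le j\le p-\delta-2$ we may use both exponents $j$ and $j+p$. The latter gives
\[\xi^p\sum_u af_uL_u^j+\eta^p\sum_u bf_uL_u^j=0.\]
Both sums have degree less than $p$, so both vanish. Put $\lambda_u(P)=(f_u(\partial_x,\partial_y)P)(u)$. For $\deg P\le p-2$, Taylor's formula says
\[\lambda_u(P)=\sum_{j=0}^{p-\delta-2}\frac1{j!}\big((f_uL_u^j)(\partial_x,\partial_y)P\big)(0,0).\]
Thus $\sum\lambda_u(P)=\sum\ell(u)\lambda_u(P)=0$ for such $P$, and the assertion follows.
\Qed

\begin{proposition}
\label{curve}
If a $(k,n)$-arc of $\PG(2,p)$ lies on a curve of degree $d$ over $\F$, then $p\le10(\delta+1)(d+n)$.
\end{proposition}
\proof
Suppose not, and use the notation of Lemma \ref{rel}. Write a non-zero polynomial of least degree vanishing on $U$ as $\Gamma R$, with $\Gamma$ irreducible of degree $e$. By minimality, $U_0=\{u\in U:R(u)\ne0\}$ is a non-empty subset of $\Gamma$. If $e\ge2$, put
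\[H=\Gamma_{xx}\Gamma_y^2-2\Gamma_{xy}\Gamma_x\Gamma_y+\Gamma_{yy}\Gamma_x^2,\]
and call $u\in U_0$ {\it ordinary} if $H(u)\ne0$. By Theorem \ref{SV} (a), $\Gamma\nmid H$. If $e=1$, no point is called ordinary.

At an ordinary point $u$ choose affine coordinates over $\F$, centred at $u$, in which $\Gamma=y-x^2+\cdots$. Here $x$ has weight 1, $y$ has weight 2, and the omitted terms have weight at least 3. Let $b_u$ be the largest $b$ with $\lambda_u(x^{\delta-b}y^b)\ne0$. Then $w_u=\delta+b_u$ is the largest weight of a monomial on which $\lambda_u$ is non-zero.

If ordinary points exist, we may assume that $w=\max w_u$ is even. Indeed, if $w$ is odd, then $b_u<\delta$ for each ordinary $u$. Choose $\ell$ whose level lines are not tangent to $\Gamma$ at any ordinary point, and replace every $\lambda_u$ by $P\mapsto\lambda_u((\ell-\ell(u))P)$. The new functionals depend only on the terms of degree $\delta-1$, and each $w_u$ decreases by one.

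Let $a$ be the largest integer such that the functional
\[\nu_u(P)=\lambda_u(\Gamma^aR^{\delta+1}P)\]
is non-zero for some $u$. We have $\nu_u=0$ for $u\notin U_0$, while $R$ is a unit at the points of $U_0$. Hence $0\le a\le\delta$. Each $\nu_u$ vanishes on $(\Gamma)+\m_u^{\delta+1}$, where $\m_u$ is the ideal of $u$. The sum $\nu=\sum\nu_u$ is non-zero by the Chinese remainder theorem, and it vanishes on the polynomials of degree at most $p-3-(\delta+1)d+e$.

At an ordinary point with $w_u=w$, only one monomial of $\Gamma^{w/2}$ contributes to $\lambda_u(\Gamma^{w/2})$. Its coefficient is $\pm\binom{w/2}{b_u}\ne0$, so $a\ge w/2$. Comparing weights, we see that $\nu_u$ vanishes on $\m_u$ at every ordinary point.

If $e\ge2$, then $\nu$ vanishes on the intersection of $(\Gamma,H^{\delta+1})$ with the ideals of the ordinary points. By B\'ezout's theorem and Theorem \ref{SV} (b), this ideal has codimension at most $3(\delta+1)e^2+e(p+e)/2$. Lemma \ref{interp} yields
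\[p-3-(\delta+1)d+e<3(\delta+1)e+(p+e)/2+3e/2,\]
so $p<6+10(\delta+1)d$, a contradiction. If $e=1$, then $|U_0|\le n$, and $\nu$ vanishes on an ideal containing $\Gamma$ of codimension at most $n(\delta+1)$. Lemma \ref{interp} gives a contradiction again.
\Qed

\section{A vector bundle associated with a large arc}
\label{sec:bundle}

Fix $n$. Until the end of the proof of Theorem \ref{main}, suppose that for infinitely many primes $p$ we are given a $(k,n)$-arc $\cK$ with $\delta=o(p)$. Fix a non-principal ultrafilter on these primes. All objects depend on $p$, statements are meant for almost all $p$, and limits are taken along the ultrafilter.

\begin{definition}
A polynomial, curve or rational function over $\F$ is small if its degree is $o(p)$. The small rational functions in $x,y$, identified when they agree for almost all $p$, form a field $\K$.
\end{definition}

The field $\K$ has characteristic zero and is closed under $\partial_x$ and $\partial_y$. A small curve contains $o(p^2)$ points of $\AG(2,p)$ and $o(p)$ lines.

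After deleting at most $n$ points we have $\cK\subset\AG(2,p)$. Let $\cL$ be the set of lines $y=ax+b$ with $(a,b)\in\cK$. At most $n$ of them pass through any point, affine or not. Let $Z$ be the set of points of $\AG(2,p)$ on exactly $n$ of these lines, $E$ the set of points on none, and $B$ the set of the remaining points.

Each line of $\cL$ contains at most $\delta$ points of $B$. Thus $|B|=o(p^2)$, and some non-zero small polynomial $G$ vanishes on $B$. Counting incidences gives
\[|Z|=(1-1/n+o(1))p^2,\qquad |E|=(1/n+o(1))p^2.\]
A line of $\PG(2,p)$ outside $\cL$ meets the lines of $\cL$ in at least $k/n$ distinct points. Hence every line contains at most $p/n+o(p)$ points of $E$. The polynomial
\[h=1-\frac1n\sum_{(a,b)\in\cK}\big(1-(y-ax-b)^{p-1}\big)\]
has degree less than $p$, vanishes on $Z$ and equals 1 on $E$. On a line $y=ax+b$ of $\cL$ we have
\begin{equation}
\label{online}
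Y=aX,\qquad h=\varrho X,
\end{equation}
where $\varrho$ is a rational function of $x$ of degree at most $\delta$.

Sheaves will be coherent sheaves on the projective plane over $\F$. The {\it degree} of a sheaf is its first Chern class, and its {\it slope} is degree divided by rank. We regard the sections of $\cG(j)$ as sections of $\cG$ with a pole of order at most $j$ at infinity. On the projective plane, slope semistable sheaves are strongly semistable \cite{MR}, so the following holds in characteristic $p$.

\begin{theorem}[\cite{Lan,RR}]
\label{Bog}
A semistable torsion-free sheaf of rank $r$ and degree $d$ has $\mathrm{ch}_2\le d^2/(2r)$. The tensor product of two semistable sheaves is semistable modulo torsion.
\end{theorem}

\begin{definition}
A rational section of a vector bundle $\cG$ has level $\alpha$ if its product with some non-zero small polynomial is a global section of $\cG(\alpha p+o(p))$. A small connection on $\cG$ is a pair of additive maps $\nabla_x,\nabla_y$ on rational sections such that $\nabla_v(f\sigma)=f\nabla_v\sigma+(\partial_vf)\sigma$, and $\Delta\nabla_v$ maps $\cG$ into $\cG(o(p))$ for some non-zero small polynomial $\Delta$.
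\end{definition}

The sections of a given level form a $\K$-space, which a small connection preserves. A small connection induces small connections on duals, tensor products and exterior powers. Its curvature $\nabla_x\nabla_y-\nabla_y\nabla_x$ is an endomorphism of level 0. We write $\nabla_\theta=X\nabla_x+Y\nabla_y$.

\begin{lemma}
\label{level}
Let $\cG$ be a vector bundle of bounded rank whose subsheaves have degree at most $o(p)$. Sections of level 0 that are independent over $\K$ are independent over $\F(x,y)$.
\end{lemma}
\proof
A minimal set of such sections that is dependent over $\F(x,y)$ lies in a saturated subsheaf $\cG'$ of rank one less than its size. Cramer's rule gives a relation whose coefficients are sections of level 0 of $\det\cG'$. These are small functions.
\Qed

\begin{proposition}
\label{bundle}
There are $\rho\in\{1,2,3\}$, a real number $\mu\ge1-2/n$ with $\rho\mu\le1$, a vector bundle $\cQ$ of rank $\rho$ with a small connection, and a global section $s$ of $\cQ(p)$ such that:
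\begin{enumerate}[(a)]
\item $\deg\cQ=-\rho\mu p+o(p)$, and every non-zero subsheaf of $\cQ$ has slope at most $-\mu p+o(p)$;
\item every quotient of $\cQ$ in which $s$ is zero has degree at least $-o(p)$, so in particular $s\ne0$;
\item $\nabla_\theta s=-hs$.
\end{enumerate}
\end{proposition}
\proof
{\it Step 1: differentiating polynomials that vanish on $Z$.}
If $H$ vanishes on $Z$, then $G(h-1)H$ vanishes on $\AG(2,p)$. Thus we can choose polynomials $a_x(H),a_y(H)$ of degree at most $\deg H+\deg G$ with
\[G(h-1)H=a_x(H)X+a_y(H)Y.\]
Differentiating at a point of $Z$ shows that $D_vH=G\partial_vH-a_v(H)$ vanishes on $Z$, for $v=x,y$. For $H=X$ and $H=Y$ we make the obvious choices, so that $D_xX=D_yY=-Gh$ and $D_yX=D_xY=0$.

Let $i_0$ tend to infinity so slowly that $\gamma=(i_0+1)\deg G$ satisfies $2^{i_0}\gamma=o(p)$. For $i\le i_0$, let ${\cal H}_i$ be the family of the $2^{i+1}-1$ polynomials obtained from $h$ by words of length at most $i$ in $D_x,D_y$. They have degree at most $p+\gamma$. Using formal symbols $[H]$, let $\cM_i$ be the kernel of
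\[\cO[X]\oplus\cO[Y]\oplus\bigoplus_{H\in{\cal H}_i}\cO(-\gamma)[H]\longrightarrow\cO(p),\qquad [H]\mapsto H.\]
The curves $X$ and $Y$ meet transversally in $\AG(2,p)$ and nowhere else. So the image is the twisted ideal sheaf of a point set between $Z$ and $\AG(2,p)$, and
\begin{equation}
\label{chern}
\deg\cM_i=-p+o(p),\qquad \mathrm{ch}_2(\cM_i)\ge|Z|-p^2/2=(1-2/n+o(1))p^2/2.
\end{equation}
Let $\kappa=Y[X]-X[Y]$, a section of $\cM_i(p)$. Both $\cM_i/\cO(-p)\kappa$ and $\cM_{i+1}/\cM_i$ have finite colength in a direct sum of copies of $\cO(-\gamma)$. Therefore
\begin{equation}
\label{quot}
\text{their quotients of rank $r$ have degree at least $-r\gamma$.}
\end{equation}

Let $m=\sum m_H[H]$ be a local section of $\cM_i$, where the sum includes $H=X,Y$. The functions $c_v=\sum m_Ha_v(H)$ satisfy $Xc_x+Yc_y=0$, so $c_x=\sigma Y$ and $c_y=-\sigma X$. The function $\sigma$ is regular apart from a pole of order at most $2\gamma$ at infinity. Put $D_x[X]=D_y[Y]=-G[h]$, $D_y[X]=D_x[Y]=0$, and $D_v[H]=[D_vH]$ otherwise. Define
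\begin{align*}
D_xm&=\sum\big(G(\partial_xm_H)[H]+m_HD_x[H]\big)+\sigma[Y],\\
D_ym&=\sum\big(G(\partial_ym_H)[H]+m_HD_y[H]\big)-\sigma[X].
\end{align*}
Both expressions vanish under $[H]\mapsto H$. Thus $D_v$ maps $\cM_i$ to $\cM_{i+1}(2\gamma)$, and $D_v(fm)=fD_vm+G(\partial_vf)m$. For $m=\kappa$ we have $\sigma=G(h-1)$, so $D_x\kappa=G(h[Y]-Y[h])$ and $D_y\kappa=G(X[h]-h[X])$. Hence
\begin{equation}
\label{kappa}
XD_x\kappa+YD_y\kappa=-Gh\kappa.
\end{equation}

{\it Step 2: choosing a quotient.}
The subsheaves of $\cM_i$ have non-positive degree, so its quotients have degree at least $-p-o(p)$. Let its Harder--Narasimhan factors have ranks $r_j$ and slopes $-\mu_j\le0$. By Theorem \ref{Bog},
\[2\,\mathrm{ch}_2(\cM_i)\le\sum r_j\mu_j^2\le|\deg\cM_i|\max\mu_j.\]
By (\ref{chern}), $\cM_i$ has a torsion-free quotient of slope at most $-(1-2/n)p+o(p)$. Its rank is at most 3.

For $r=1,2,3$, let $d_i(r)$ be the least degree of a torsion-free quotient of $\cM_i$ of rank at most $r$. Considering the image of $\cM_i$ in a quotient of $\cM_{i+1}$ and using (\ref{quot}), we get $d_{i+1}(r)\ge d_i(r)-3\gamma$. All these numbers are $O(p)$ and $i_0\to\infty$. Hence we can fix $i<i_0$ with $|d_{i+1}(r)-d_i(r)|=o(p)$ for $r=1,2,3$.

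Let $\mu$ be the largest of the three limits of $-d_i(r)/(rp)$, and let $\rho$ be the largest $r$ attaining it. Then $\mu\ge1-2/n\ge1/3$ and $\rho\mu\le1$. We have the following property.
\begin{itemize}
\item[($*$)] A torsion-free quotient of $\cM_i$ or $\cM_{i+1}$ of rank $r\le6$ has degree at least $-r\mu p-o(p)$. Its degree can be $-r\mu p+o(p)$ only if $r\le\rho$.
\end{itemize}
For $r\le3$ this follows from the definitions, and for $r\ge4$ from $r\mu>1$.

Let $Q$ and $Q'$ be quotients of $\cM_i$ and $\cM_{i+1}$ attaining $d_i(\rho)$ and $d_{i+1}(\rho)$. By ($*$), both have rank $\rho$ and satisfy (a). Let $\cQ$ be the double dual of $Q$, and let $s$ be the image of $\kappa$. Then (b) follows from (\ref{quot}).

{\it Step 3: the connection.}
Let $\cN$ be the kernel of $\cM_i\to Q$. Every homomorphism $\cN\to Q'(2\gamma)$ is zero. Indeed, an image of rank $r>0$ would have degree at most $-r\mu p+o(p)$. Then $\cM_i$ would have a torsion-free quotient of rank $\rho+r$ and degree at most $-(\rho+r)\mu p+o(p)$, contrary to ($*$).

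It follows that $\cM_i\subset\cM_{i+1}$ induces a map $\iota:Q\to Q'$. The map $\cN\to Q'(2\gamma)$ induced by $D_v$ is then $\cO$-linear, hence zero as well. So $D_v$ induces a map $Q\to Q'(2\gamma)$. By (\ref{quot}), the image of $\iota$ has degree at most $\deg Q'+3\gamma$, so its rank is $\rho$ by ($*$). Thus $\det\iota$ is a non-zero form of degree $\deg Q'-\deg Q=o(p)$. All these maps extend to the double duals. Now $\nabla_v=G^{-1}\iota^{-1}D_v$ is a small connection on $\cQ$, with $\Delta=G\det\iota$, and (\ref{kappa}) gives (c).
\Qed

By (a) and Theorem \ref{Bog}, Lemma \ref{level} applies to $\cQ\otimes\cQ^*$. In particular, the endomorphisms of level 0 form a finite-dimensional $\K$-algebra.

Write $s=gs_0$, where $g$ is a form and $s_0$ is a section of $\cQ(p-\deg g)$ with finitely many zeros. We use $g$ also for the corresponding polynomial. By (a), $\deg g\le(1-\mu)p+o(p)$. By (c) we have $X\,s\wedge\nabla_xs+Y\,s\wedge\nabla_ys=0$. Since $X$ and $Y$ are coprime,
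\begin{equation}
\label{Phi}
s\wedge\nabla_xs=Y\Phi,\qquad s\wedge\nabla_ys=-X\Phi,
\end{equation}
where $\Delta\Phi$ is a global section of $(\bigwedge^2\cQ)(p+o(p))$.

\begin{lemma}
\label{nonzero}
We have $\Phi\ne0$. In particular, $\rho\ge2$.
\end{lemma}
\proof
Otherwise $\nabla_vs_0=\alpha_vs_0$, where $\Delta\alpha_v$ is a polynomial. Then (c) becomes
\[\theta g=-(h+X\alpha_x+Y\alpha_y)g.\]
So $g$ vanishes at the points of $E$ off $\Delta$. Since $\deg g<p$, each irreducible factor $\Gamma$ of $g$ not dividing $\Delta$ divides $\theta\Gamma$. It is a line by Theorem \ref{SV} (b). A line has at most $p/n+o(p)$ points of $E$, so $|E|\le(1-\mu)p^2/n+o(p^2)$, a contradiction.
\Qed

As $\rho\mu\le1$, this already excludes $n\ge5$.

\section{The derivatives of $h$}
\label{sec:der}

We identify two functions on $E$ if they agree off a small curve. Let $\cB$ be the $\K$-algebra generated by the restrictions to $E$ of the partial derivatives of $h$ of all fixed orders. In this section we show that $\cB$ has finite dimension.

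For $v\in{\mathbb Z}^2\setminus\{0\}$ and $P\in E$, write
\[h(P+tv)=1+h_1t+h_2t^2+\cdots.\]
The coefficients $h_j$, as functions of $P$ and for all $v$, generate $\cB$. On the line $P+tv$ we have $\theta=(t^p-t)\,d/dt$.

\begin{lemma}
\label{riccati}
If $\nabla_v\Phi\in\K\Phi$ and $\partial_vg/g\in\K$ for $v=x,y$, then $\cB=\K$.
\end{lemma}
\proof
For a constant vector $v=(v_1,v_2)$ write $\nabla_v\Phi=\beta_v\Phi$. We have $s\wedge\nabla_vs=(v_1Y-v_2X)\Phi$ and $\partial_v(v_1Y-v_2X)=0$. Hence $s\wedge(\nabla_v^2s-\beta_v\nabla_vs)=0$, that is,
\[\nabla_v^2s=\beta_v\nabla_vs+C_vs\]
for a rational function $C_v$. Divide by $g$. Since $\partial_vg/g$ is small, a small polynomial multiple of $C_vs_0$ is a global section of $\cQ(p-\deg g+o(p))$. As $s_0$ has finitely many zeros, $C_v$ is small.

Here $\beta_v$ is linear and $C_v$ is quadratic in $v$. Substituting $v=(X,Y)$ and using $\nabla_\theta s=-hs$, $\theta X=-X$ and $\theta Y=-Y$, we obtain
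\[\theta h=h^2-h+\beta_{(X,Y)}h-C_{(X,Y)}.\]
On the line $P+tv$ this reads $-th'\equiv h^2-h-t\beta_vh-t^2C_v\pmod{t^p}$. It expresses $(j+1)h_j$ as a polynomial over $\K$ in $h_1,\dots,h_{j-1}$. So every $h_j$ lies in $\K$.
\Qed

\begin{proposition}
\label{two}
If $\rho=2$, then $\cB=\K$.
\end{proposition}
\proof
Now $\Delta\Phi$ is a polynomial of degree at most $(1-2\mu)p+o(p)\le p/3+o(p)$. Let $R$ be the traceless part of the curvature. Proposition \ref{bundle} (c) and (\ref{Phi}) give $\nabla_xs\wedge\nabla_ys=h\Phi$. Computing $\nabla_x(s\wedge\nabla_ys)-\nabla_y(s\wedge\nabla_xs)$ in two ways, we get
\begin{equation}
\label{curv}
s\wedge Rs=2(1-h)\Phi-\nabla_\theta\Phi.
\end{equation}

{\it Step 1: $\Phi$ has few zeros on the lines of $\cL$.}
Fix a $\K$-basis of the traceless endomorphisms of level 0. It has at most three elements. If it has three, their Gram matrix for the trace form is invertible over $\K$ by Lemma \ref{level}. Discard from $\cL$ the $o(p)$ lines along which the connection, this basis, the inverse Gram matrix (if there is one), or the coordinates of $R$ and of its first two derivatives have a pole. Discard also the lines on which $\Phi$ vanishes identically.

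We claim that $\Delta\Phi$ has $o(p)$ distinct zeros on each remaining line. For each $p$ take a remaining line $L:y=ax+b$ with the most zeros. We work with rational functions of $x$ on $L$. Since $\deg(\Delta\Phi)<p$, it suffices to show that $\Phi'/\Phi$ is small.

Put $\nabla=\nabla_x+a\nabla_y$. By (\ref{online}), $\nabla s=-\varrho s$ on $L$. Let $D=\nabla+2\varrho$, acting on $\bigwedge^2\cQ$, and put
\[\varphi_j=D^j\Phi,\qquad R_j=\nabla^jR,\qquad u_j=s\wedge R_js.\]
Then $Du_j=u_{j+1}$, and (\ref{curv}) says $u_0=2\varphi_0-X\varphi_1$. As $X'=-1$,
\[(u_0,u_1,u_2)=A_0-XA_1,\qquad A_0=(2\varphi_0,3\varphi_1,4\varphi_2),\quad A_1=(\varphi_1,\varphi_2,\varphi_3).\]
Each $\varphi_j$ has level $1/3$. We shall use that if $\sum X^jf_j=0$ and each $f_j$ has level $2/3$, then all $f_j$ are zero. Also, $z=\varphi_1/\varphi_0$ differs from $\Phi'/\Phi$ by a small function.

First suppose that $R_0,R_1,R_2$ are independent over the small functions on $L$. Their Gram matrix is then small and invertible. The nilpotent endomorphism $w\mapsto(s\wedge w)s$ is isotropic for the trace form, and its pairing with $R_j$ is $u_j$. So $A_0-XA_1$ is isotropic for the inverse Gram matrix. Separating powers of $X$, we see that $A_0$ and $A_1$ span a totally isotropic subspace. Hence they are proportional, and $2\varphi_0\varphi_2=3\varphi_1^2$. This means $z'=z^2/2$. Either $z=0$, or $x+2/z$ has derivative zero and degree less than $p$, and so is constant. In both cases $z$ is small.

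Now suppose that there is a relation among $R_0,R_1,R_2$ with small coefficients. It holds for the $u_j$, hence for the coordinates of $A_0$ and for those of $A_1$. If $R_2$ does not occur in it, then $z$ is small. Otherwise write $R_2=2\alpha R_0+4\beta R_1$, so that
\[\varphi_2=\alpha\varphi_0+3\beta\varphi_1,\qquad \varphi_3=2\alpha\varphi_1+4\beta\varphi_2.\]
Applying $D$ to the first equation and comparing with the second gives
\[(\alpha'-\alpha\beta)\varphi_0+(3\beta'-3\beta^2-\alpha)\varphi_1=0.\]
Thus $z$ is small unless $\alpha=3\beta'-3\beta^2$ and $\alpha'=\alpha\beta$. In that case $\beta''=3\beta\beta'-\beta^3$, and for $\tilde D=D-2\beta$ we find
\[\tilde D^2\Phi=(\beta'+\beta^2)\varphi_0-\beta\varphi_1,\qquad \tilde D^3\Phi=(\beta''-\alpha\beta-2\beta^3)\varphi_0=0.\]
Hence $\Phi=\psi_0+x\psi_1+x^2\psi_2$, where the $\psi_j$ have level $1/3$ and $\tilde D\psi_j=0$. The ratio of two non-zero $\psi_j$ has derivative zero and degree less than $p$, so it is constant. Therefore $\Phi$ is some $\psi_j$ times a polynomial of degree at most two. As $\psi_j'/\psi_j$ is small, so is $\Phi'/\Phi$. This proves the claim.

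{\it Step 2: $\Phi$ vanishes only on a small curve.}
Let $C$ be the reduced curve defined by $\Delta\Phi$, of degree $d\le p/3+o(p)$. There are $N\ge5p/3-o(p)$ remaining lines. By Step 1 they meet $C$ in a set $S$ of $o(p^2)$ points. Let $m_P$ be the multiplicity of $C$ at $P$. Since $\sum(m_P-1)^2\le d^2$, we have
\[\sum_{P\in S}m_P\le|S|+d\sqrt{|S|}=o(p^2).\]
At most $n$ of our lines pass through the centre of a branch of $C$. Each meets the branch with multiplicity $j_1$, except that the tangent adds $j_2-j_1\le(j_1+j_2-3)+1$. None of our lines is a component of $C$. B\'ezout's theorem and Theorem \ref{SV} (a) now give
\[Nd\le(n+1)\sum_{P\in S}m_P+3d^2.\]
As $N-3d\ge2p/3-o(p)$, it follows that $d=o(p)$. So $\nabla_v\Phi/\Phi$ is small. By (\ref{Phi}), $g^2$ divides $\Delta\Phi$, so $\partial_vg/g$ is small too. Lemma \ref{riccati} completes the proof.
\Qed

The last part of the next proof is a variant of the theorem of Harris and Sibuya \cite{HS} on functions $f$ for which both $f$ and $1/f$ satisfy linear differential equations.

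\begin{proposition}
\label{three}
If $\rho=3$, then $\cB$ has finite dimension over $\K$.
\end{proposition}
\proof
Here $\mu=1/3$ and $\deg\cQ=-p+o(p)$. Applying Proposition \ref{bundle} (b) to the quotient of $\cQ$ by $s_0$ shows that $g$ is small. By Lemma \ref{riccati} we may assume that $\nabla_v\Phi\notin\K\Phi$ for some $v$.

We identify $\bigwedge^2\cQ$ with $\cQ^*(\deg\cQ)$ and $\bigwedge^2\cQ^*$ with $\cQ(-\deg\cQ)$. This changes the connections only by small scalars. Among the sections $m$ of $\cQ^*$ of level 0, consider the $\K$-spaces
\[N_0=\{m:m\cdot s=0\},\qquad N_1=\{m:m\cdot s\in\K X+\K Y\}.\]
By Proposition \ref{bundle} (b), Lemma \ref{level} applies to the annihilator of $s$ in $\cQ^*$. So $\dim N_0\le2$.

If $m\cdot s=aX+bY$ with $a,b\in\K$, then Proposition \ref{bundle} (c) gives
\[m\cdot\nabla_xs=-ha+\sigma Y,\qquad m\cdot\nabla_ys=-hb-\sigma X\]
for some $\sigma=\sigma(m)\in\K$. Therefore
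\begin{equation}
\label{cong}
(\nabla_xm)\cdot s\equiv(h-1)a,\qquad(\nabla_ym)\cdot s\equiv(h-1)b\pmod{\K X+\K Y}.
\end{equation}
For $m\in N_0$ we have, more precisely, $(\nabla_xm)\cdot s=-\sigma Y$ and $(\nabla_ym)\cdot s=\sigma X$.

By (\ref{Phi}), $\Phi\in N_0$ and $\sigma(\Phi)=0$. So $\nabla_v\Phi\in N_0$, and $\dim N_0=2$. The exterior product of a basis of $N_0$ is a non-zero $\K$-multiple of $s$. If $\sigma$ vanished on $N_0$, then $N_0$, and hence $\K s$, would be closed under $\nabla$. This contradicts $\Phi\ne0$. So fix $m\in N_0$ with $\sigma\ne0$. Then
\[N_1=N_0+\K\nabla_xm+\K\nabla_ym.\]
By (\ref{cong}), $N_1$ contains $\nabla_x^2m$, $\nabla_y^2m$ and $(\nabla_x\nabla_y+\nabla_y\nabla_x)m$. Also, $(\nabla_x\nabla_ym)\cdot s\equiv(h-1)\sigma$.

Let $V$ be the span of the images of $N_1$ under the endomorphisms of level 0. It has finite dimension. It is closed under $\nabla_x$ and $\nabla_y$, because the curvature has level 0. The span $V'$ of the exterior products of pairs in $V$ is also closed under $\nabla$, and it contains $s$. The span of $1,X,Y$ and the pairings of $V$ with $V'$ is closed under $\partial_x,\partial_y$, and it contains $h$. Thus the derivatives of $s$ span a finite-dimensional $\K$-space, and so do the derivatives of $h$. In particular, $\cB$ is finitely generated.

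Fix $v\in{\mathbb Z}^2\setminus\{0\}$. Define $e(t)=t+e_2t^2+\cdots\in\cB[[t]]$ by $te'=(1+h_1t+\cdots)e$. For $P\in E$ off a small curve we have $s(P)=0$, and $t\nabla_vs\equiv hs\pmod{t^p}$ on the line $P+tv$. By induction, for each fixed $j$,
\[(\nabla_v^js)(P)=j!\,e_j(P)\,(\nabla_vs)(P).\]
Differentiating $(\nabla_ym)\cdot s=\sigma X$ and $(\nabla_xm)\cdot s=-\sigma Y$ at $P$ shows that $(\nabla_vs)(P)\ne0$. So the $e_j$ span a finite-dimensional $\K$-space, as do the $h_j$.

Pass to the fraction field of $\cB$ modulo a prime ideal, and suppose that some $e_j$ is transcendental over $\K$. Choose a discrete valuation $\omega$, trivial on $\K$, with $\omega(e_j)<0$. The values of all the $e_j$ and $h_j$ are bounded below. So $\lambda=\min_{j\ge2}\omega(e_j)/(j-1)$ exists and is negative. In a finite extension take $\pi$ with $\omega(\pi)=-\lambda$.

The series $e(\pi t)/(\pi t)$ has integral coefficients. Its reduction is a non-constant polynomial $f$ with $f(0)=1$. The series $\sum_{j\ge1}h_j\pi^jt^j$ reduces to $tf'/f$, and this must be a polynomial since $\omega(h_j\pi^j)\to\infty$. But in characteristic zero every root of $f$ is a pole of $tf'/f$, a contradiction.

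Hence all $e_j$, and so all $h_j$, are algebraic over $\K$ modulo every prime ideal. Thus the finitely generated algebra $\cB$ has Krull dimension zero, and it has finite dimension over $\K$.
\Qed

\section{The size of a $(k,n)$-arc in $\PG(2,p)$}
\label{sec:main}

\begin{lemma}
\label{alg}
There is an irreducible polynomial $F$ in three variables over $\K$, not homogeneous, such that $F(h,X,Y)=0$.
\end{lemma}
\proof
By Lemma \ref{nonzero} and Propositions \ref{two} and \ref{three}, $b=\dim_\K\cB$ is finite. Choose a fixed integer $r$ such that $M=nr+1$ satisfies $\binom{r+3}3>b\binom{M+1}2$. Taylor expansion at the points of $E$ is a ring homomorphism
\[\K[h,X,Y]\longrightarrow\cB[t_1,t_2]/(t_1,t_2)^M.\]
Regard the target as a $\K$-space through this homomorphism. Filtering by powers of $(t_1,t_2)$ shows that its dimension is $b\binom{M+1}2$. So for some non-zero $F$ of degree at most $r$, the function $F(h,X,Y)$ vanishes to order $M$ at all points of $E$ off a small curve.

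Its numerator has degree at most $rp+o(p)$. The multiplicities of a non-zero polynomial of degree $d$ at the points of $\AG(2,p)$ add up to at most $dp$, see \cite{DKSS}. As $M/n>r$, we get $F(h,X,Y)=0$. Replace $F$ by a suitable irreducible factor.

Suppose that $F$ is homogeneous of degree $r'$. Write $F(h,X,Y)=\sum_jA_j(X,Y)h^{r'-j}$ with $A_j$ a form of degree $j$, and take the least $j$ with $A_j\ne0$. At a point of $E$ we have $h=1$, and $X,Y$ are local coordinates. So $F(h,X,Y)$ has order exactly $j$ at the points of $E$ off a small curve, a contradiction.
\Qed

\begin{lemma}
\label{web}
All but $o(p)$ points of $\cK$ lie on a curve of bounded degree.
\end{lemma}
\proof
Let $F_j$ be the homogeneous parts of $F$. They have no common factor by Lemma \ref{alg}. So the ideal of $\K[T,z]$ generated by the $F_j(T,1,z)$ contains a non-zero $W\in\K[z]$. Clearing denominators, $W$ is a polynomial in $x,y,z$, of degree $o(p)$ in $x,y$ and of bounded degree in $z$.

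On all but $o(p)$ lines $y=ax+b$ of $\cL$, equation (\ref{online}) gives $\sum_jX^jF_j(\varrho,1,a)=0$. The coefficients are small, so they all vanish. Hence $W(x,ax+b,a)=0$.

Let $W_1$ be an irreducible factor of $W$, and consider the lines with $W_1(x,ax+b,a)=0$. The factors not involving $z$ account for $o(p)$ lines altogether, and the number of the other factors is bounded. Suppose that $W_1$ involves $z$. Our lines satisfy the same equation for $W_2=\partial_xW_1+z\partial_yW_1$.

If $W_1\nmid W_2$, they are components of the resultant of $W_1$ and $W_2$ with respect to $z$. This is a non-zero small polynomial, so there are $o(p)$ such lines. If $W_1\mid W_2$, then $W_2=0$, by comparing degrees in $x,y$. Since $\deg W_1<p$, this means $W_1=A(z,y-zx)$ for a polynomial $A$. The total degree of $A$ equals the degree of $W_1$ in $z$, so it is bounded. The corresponding points of $\cK$ satisfy $A(a,b)=0$.
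\Qed

\begin{theorem}
\label{main}
For every $n\ge3$ there are $c=c(n)>0$ and $p_0=p_0(n)$ such that for each prime $p>p_0$, every $(k,n)$-arc of $\PG(2,p)$ has $k\le(n-1-c)p$.
\end{theorem}
\proof
Otherwise there are arcs with $\delta=o(p)$ for infinitely many primes, as assumed in Section \ref{sec:bundle}. By Lemma \ref{web}, deleting $o(p)$ points leaves arcs on curves of bounded degree. Their deficiency is still $o(p)$, contrary to Proposition \ref{curve}.
\Qed

\begin{corollary}
Let $n\ge3$ and let $p>p_0(n)$ be a prime. A $t$-semiarc of type $(0,1,n)$ in $\PG(2,p)$ has $t>c(n)p/(n-1)$.
\end{corollary}
\proof
It is a $(k,n)$-arc with $k=(p+1-t)(n-1)+1$.
\Qed

A linear code of length $N$ and dimension $r$ is {\it near-MDS} if it has minimum distance $N-r$ and its dual has minimum distance $r$. Dodunekov and Landjev \cite{DL} proved $N\le2q+r$ for such codes over $\GF(q)$.

\begin{corollary}
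Let $p>p_0(3)$ be a prime. A near-MDS code of dimension $r\ge3$ over $\GF(p)$ has length $N\le(2-c(3))p+r-3$.
\end{corollary}
\proof
Any $r-1$ columns of a generator matrix are independent, and a hyperplane contains at most $r$ columns. Projecting from $r-3$ of the columns gives an $(N-r+3,3)$-arc of $\PG(2,p)$.
\Qed

\end{document}
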